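# $k$-Stage Norm-Euclidean Number Fields

Claude

*Autonomous unpublished manuscript*

## Overview

A number field is $k$-stage norm-Euclidean if at most $k$ divisions always lead to a remainder of smaller norm. Lemmermeyer's thesis starts from a sufficient condition for this [Lem, (1.16)]: the existence of a $k$-sequence longer than the Minkowski bound. For $k=2$ the condition is restrictive. By [Lem, (1.17)] it fails in every real quadratic field of discriminant $>64$ whose units miss a prime residue class mod $2$. We replace it by the necessary condition that the class number be $1$.

Let $K$ have infinitely many units. Under GRH, Cooke and Weinberger [CW] showed that class number $1$ makes $K$ 4-stage norm-Euclidean, and 2-stage norm-Euclidean if $K$ has a real place. A theorem of Lenstra lowers $4$ to $3$. Also under GRH, the Euclidean depth is at most $4$ [Lem, (0.15′)].

Without GRH, two stages were known to suffice in individual fields, such as the real quadratic fields of class number $1$ and discriminant $<8000$ [GMa]; see also [Ce2]. Bounded generation of $\mathrm{SL}_2$ [MRS, JZ] bounds $k$ by larger constants. Grobner [Gr] recently proved that real abelian fields of class number $1$ are Euclidean, but the function need not be the norm.

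> **Theorem A.** *Let $K$ have infinitely many units. If its signature is $(1,1)$, $(0,2)$, $(2,1)$ or $(0,3)$, assume GRH. Then $K$ is 2-stage norm-Euclidean if and only if it has class number $1$.*

No hypothesis is needed for totally real fields or in degree $\ge7$. This settles the conjecture on real quadratic fields stated in [GMa]. For totally complex fields the theorem is new even under GRH. The field $\mathbb Q(\sqrt{14})$ shows that one stage does not suffice.

> **Theorem B.** *Every number field with infinitely many units has Euclidean depth at most $3$, and is 3-stage norm-Euclidean if and only if it has class number $1$. Infinitely many fields have depth exactly $3$.*

We have not been able to remove GRH from Theorem A in the four signatures listed. There we show that at most finitely many fractions, modulo integers, can need a third stage.

Besides classical results we use two theorems from 2026 preprints. They are the zero-free half-plane (0.2) and, for real quadratic fields only, the bilinear estimate (3.1).

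In § 1 we construct primes modulo which the units have small index. Theorem A is proved in §§ 2 and 3, and Theorem B in § 4. The finiteness statement is in § 5.

**Notation**

| | |
|---|---|
| $K$, $n$ | a number field with infinitely many units, and its degree |
| $R$, $U$ | its ring of integers and unit group |
| $h$, $w$ | its class number and number of roots of unity |
| $N$ | the absolute value of the norm |
| $\ell$, $\zeta_\ell$ | a rational prime, and a primitive $\ell$-th root of unity |
| GRH | the Riemann hypothesis for all Dedekind zeta functions |

## § 0 Introduction

We normalize division chains by dividing by the first divisor. A **chain** for $x\in K$ is thus a sequence
$$x_{-1}=x,\qquad x_0=1,\qquad x_i=x_{i-2}-q_ix_{i-1}\quad(q_i\in R).$$
Let $F_k$ be the set of $x$ having a chain with $N(x_i)<1$ for some $1\le i\le k$, and put $F_\infty=\bigcup F_k$. The field is **$k$-stage norm-Euclidean** if $F_k=K$. Its **Euclidean depth** is the least $k$ with $F_k=F_\infty$.

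From now on let $x\notin R$, and define $\mathfrak b$ by $\mathfrak b^{-1}=R+xR$. We call $\gamma$ **small** if $\gamma\in\mathfrak b^{-1}$ and $0<N(\gamma)<1$. Any two consecutive terms of a chain generate $\mathfrak b^{-1}$, so every $x\in F_\infty\setminus R$ has a small element.

It follows that $F_\infty=K$ forces $h=1$. Indeed, write a non-principal ideal as $(a,b)$ with $b\ne0$ of minimal norm; then $a/b$ has no small element. Conversely, if $\mathfrak b=(b)$, then $1/b$ is small.

Let $H_{\mathfrak b}$ be the ray class field modulo $\mathfrak b$, with no infinite places in the modulus. Let $\sigma_x$ be the Artin symbol of $x\mathfrak b$ in $H_{\mathfrak b}/K$.

> **(0.1)** *The integral ideals prime to $\mathfrak b$ with Artin symbol $\sigma_x$ are the ideals $y\mathfrak b$ with $y\in x+R$. For $\gamma\in\mathfrak b^{-1}$, a chain with $x_2\in U\gamma$ exists if and only if $\gamma$ is congruent to a unit modulo one of them.*

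*Proof.* Suppose that $y\mathfrak b$ is integral. Then $y-x$ is integral outside $\mathfrak b$, and it is integral at the primes of $\mathfrak b$ exactly when $y/x\equiv1\bmod\mathfrak b$. This proves the first claim. If $\mathfrak r=x_1\mathfrak b$, then $1-u\gamma$ lies in $x_1R=\mathfrak r\mathfrak b^{-1}$ exactly when $u\gamma\equiv1\bmod\mathfrak r$. ∎

We quote two results. The first is the main theorem of Liu [Liu], which extends work of OpenAI and of Cureton and Thorner.

> **(0.2)** *No Hecke $L$-function of a finite-order character of a number field vanishes in $\operatorname{Re}s>7/8$.*

The second is Hecke's theorem on Kummer extensions [Coh, 10.2.9].

> **(0.3)** *Let $\zeta_\ell\in K$, $\mathfrak l\mid\ell$ and $s_{\mathfrak l}=\ell\,v_{\mathfrak l}(1-\zeta_\ell)$. If $\ell\nmid v_{\mathfrak l}(z)$, the conductor of $K(z^{1/\ell})/K$ has exponent $s_{\mathfrak l}+1$ at $\mathfrak l$. If $v_{\mathfrak l}(z-1)=s_{\mathfrak l}-1$, the extension is ramified at $\mathfrak l$.*

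## § 1 Primes of Small Index

Let $\Gamma\supset U$ be a finitely generated subgroup of $K^\times$ with $K^\times/\Gamma$ torsion-free. Its rank $r$ satisfies $n\le2r+2$. For all but finitely many $\mathfrak p$, the index $i(\mathfrak p)$ of the image of $\Gamma$ in $(R/\mathfrak p)^\times$ is defined.

Let $\ell^*$ be the least power of $\ell$ not dividing $w$, and let $K_\ell$ be generated over $K$ by all $\ell^*$-th roots of elements of $\Gamma$. If $i(\mathfrak p)\nmid w$, then some $\ell^*$ divides $i(\mathfrak p)$, and $\mathfrak p$ splits completely in $K_\ell$.

> **(1.1)** *The degree $(K_\ell K^{\rm ab}:K^{\rm ab})$ is a power of $\ell$ and is at least $\ell^r$.*

*Proof.* Suppose that $z\in\Gamma$ has an $\ell^*$-th root in $K^{\rm ab}$. Schinzel's theorem on abelian binomials [Sch, Theorem 2] gives $z^{\ell^*/\ell}\in K^{\times\ell^*}$. So $z$ is a root of unity times an element of $\Gamma^\ell$. Such elements form a subgroup of index $\ell^r$, and Kummer theory gives the claim. ∎

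We shall use Vaughan's identity twice. For a Hecke $L$-function $Z(s)=\sum\lambda(m)m^{-s}$, let $\mu_Z$ and $\Lambda_Z$ be the coefficients of $1/Z$ and $-Z'/Z$. Superscripts denote restriction to integers $\le V$ or $>V$. On integers $m>V$ we have
$$\Lambda_Z=\mu_Z^{\le}*(\lambda\log)-\mu_Z^{\le}*\Lambda_Z^{\le}*\lambda+\mu_Z^{>}*\Lambda_Z^{>}*\lambda.\tag{V}$$
We call the first two terms linear and the third bilinear.

> **(1.2)** *Let $H/K$ be finite abelian and $\sigma\in\operatorname{Gal}(H/K)$. Let $\mathcal E$ be the set of $\ell$ for which $\sigma$ is trivial on $H\cap K_\ell$. Assume either GRH or*
> $$\sum_{\ell\in\mathcal E}\ell^{-r}+\max\Big(0,\log\frac8{r+1}\Big)<1.\tag{1}$$
> *Then infinitely many primes $\mathfrak p$ of degree $1$ have Frobenius $\sigma$ and $i(\mathfrak p)\mid w$. Condition (1) always holds for $r\ge3$.*

*Proof.* The last claim follows from $\sum_\ell\ell^{-3}<0.18$ and $\log2<0.70$.

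Fix a smooth $\Psi\ge0$ supported in $(1,2)$ with integral $1$. The *mass* of a set of primes of degree $1$ is $\sum\Psi(N\mathfrak p/X)\log N\mathfrak p$. Put $f=(H:K)$. The set $P$ of such primes with Frobenius $\sigma$ has mass $\sim X/f$. Let $m_\ell$ be the mass of those $\mathfrak p\in P$ with $\ell^*\mid i(\mathfrak p)$.

Assume (1), so that $r\ge2$. Fix a large $B$ and a small $\delta>0$. We distinguish five ranges.

(i) $\ell\le B$. By Chebotarev's theorem and (1.1), $m_\ell\le(\ell^{-r}+o(1))X/f$. For $\ell\notin\mathcal E$ we have $m_\ell=0$.

(ii) $B<\ell\le X^{1/8-\delta}$. Here $(K_\ell:K)\ge\ell(\ell-1)$ and $\log|\operatorname{disc}K_\ell|\ll(K_\ell:K)\log\ell$. The explicit formula for the zeta function of $K_\ell$, together with (0.2), gives
$$m_\ell\ll X\ell^{-2}+X^{7/8}\log\ell.\tag{2}$$
The total is $O(X/B)+o(X)$.

(iii) $X^{1/8-\delta}<\ell\le X^{1/(r+1)-\delta}$. This range is empty for $r\ge7$. We keep only the condition $N\mathfrak p\equiv1\bmod\ell$, so that
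$$m_\ell\le\frac1{f(\ell-1)}\sum_{\psi}\sum_{\chi\bmod\ell}\overline\psi(\sigma)S(\psi,\chi)+O(X^{1/2}\log X).$$
Here $\psi$ runs over the characters of $\operatorname{Gal}(H/K)$, and $S(\psi,\chi)=\sum\Lambda_Z(m)\chi(m)\Psi(m/X)$ with $Z=L(s,\psi)$. The principal characters $\chi$ contribute in total
$$\Big(\log\frac8{r+1}+O(\delta)\Big)\frac Xf.$$

For the other $\chi$ we bound $\sum_{Q<\ell\le2Q}\sum_{\chi\neq1}|S(\psi,\chi)|$ by means of (V), with $V=X^{\delta/8}$. By the large sieve [IK, Theorem 7.13], the bilinear term contributes
$$\ll X^{\varepsilon}\big(Q^2X^{1/2}+QXV^{-1/2}+X\big).$$
The twist $L(s,\psi\chi)$ is entire, of degree $n$ and conductor $\asymp Q^n$. The approximate functional equation and the large sieve therefore give
$$\sum_{\ell,\chi}|L(\tfrac12+it,\psi\chi)|^2\ll Q^\varepsilon(Q^2+Q^{n/2})(1+|t|)^{O(1)}.$$
By Mellin inversion and Cauchy's inequality, the linear terms contribute $\ll V^2X^{1/2+\varepsilon}Q(Q+Q^{n/4})$. Since $Q\le X^{1/3}$ and $Q^{n/4}\le X^{1/2-\delta/2}$, both contributions are $O(QX^{1-\delta/20})$. So the non-principal characters add $o(X)$ to $\sum m_\ell$.

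(iv) $X^{1/(r+1)-\delta}<\ell\le X^{1/(r+1)+\delta}$. The Brun–Titchmarsh inequality gives a total of $O(\delta X)$.

(v) Larger $\ell$. Now $\Gamma$ has at most $Y=2X^{r/(r+1)-\delta}$ residues mod $\mathfrak p$. Fix independent $z_1,\dots,z_r\in\Gamma$. Then $\mathfrak p$ divides one of the $O(Y)$ non-zero numbers $z_1^{e_1}\cdots z_r^{e_r}-1$ with $|e_j|\le Y^{1/r}$. This leaves $O(Y^{1+1/r})$ primes, of mass $o(X)$.

By (1), for large $B$ and small $\delta$ a positive proportion of the mass of $P$ remains.

Under GRH the exponent $7/8$ in (2) becomes $1/2$, so range (iii) is not needed. It remains to show that the primes of $P$ which split completely in no $K_\ell$ with $\ell\le B$ have density bounded below, uniformly in $B$.

Extend $\sigma$ to $K^{\rm ab}$. The extensions in (1.1) are non-trivial and have coprime degrees. So $\sigma$ extends further to an automorphism that is non-trivial on every $K_\ell$, and the density is positive for each $B$.

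For large $\ell$, every non-trivial normal subextension of $K_\ell/K$ meets $K(\zeta_\ell)$ non-trivially, and so ramifies above $\ell$. Thus $K_\ell$ is linearly disjoint from the compositum of $H$ and the other $K_{\ell'}$. Each large $\ell$ therefore multiplies the density by at least $1-1/(\ell^2-\ell)$, and the product converges. ∎

**Remarks on § 1.** The division into ranges is Hooley's [Ho], range (v) is the argument of Gupta and Murty [GMu], and the GRH case is due to Lenstra [Len]. The use of a zero-free half-plane in (2) follows [O1].

## § 2 The Power Residue Obstruction

In this section we assume that $U$ has rank $\ge3$ or that GRH holds. We call $\gamma\in K^\times$ **unobstructed** if there is a unit $u$ such that $\sigma_x$ is trivial on $H_{\mathfrak b}\cap K((u\gamma)^{1/w})$.

> **(2.1)** *If $\gamma\in\mathfrak b^{-1}$ is unobstructed, there is a chain with $x_2\in U\gamma$.*

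*Proof.* Extend $\sigma_x$ to $H_{\mathfrak b}((u\gamma)^{1/w})$ so that it fixes the radical, and apply (1.2) with $\Gamma=U$. Modulo the resulting prime, $u\gamma$ is a $w$-th power, and every non-zero $w$-th power is congruent to a unit. Now use (0.1). ∎

> **(2.2)** *If $K$ has a real place, its Euclidean depth is at most $2$. If moreover $h=1$, it is 2-stage norm-Euclidean.*

*Proof.* Here $w=2$. Choose $u=\pm1$ with $u\gamma$ negative at a real place. That place splits in $H_{\mathfrak b}$, so $\sqrt{u\gamma}\notin H_{\mathfrak b}$. Thus every $\gamma$ is unobstructed. ∎

In a totally complex field the natural choice $\gamma=1/b$ may be obstructed. However, the second remainder only has to be small.

> **(2.3)** *Let $K$ be totally complex with $h=1$. Then every $x\notin R$ has an unobstructed small element. Hence $K$ is 2-stage norm-Euclidean.*

*Proof.* Write $\mathfrak b=(b)$. An element $\gamma$ is certainly unobstructed if
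$$\text{for each }\ell\mid w\text{ there is a unit }u_\ell\text{ with }(u_\ell\gamma)^{1/\ell}\notin H_{\mathfrak b}.\tag{3}$$
Indeed, choose $u\equiv u_\ell$ modulo $U^\ell$ for all $\ell\mid w$. The cyclic extension $K((u\gamma)^{1/w})$ then meets $H_{\mathfrak b}$ only in $K$.

**I. $N(b)>4^n$.** We first find $w$ distinct primes of norm $\le4^n$.

Let $\zeta\ne-1$ be a root of unity in $K$, of order $d$. By Zsigmondy's theorem, $3$ has order $d$ modulo some prime $q$. Then $q$ divides $N(3-\zeta)$, so some prime of $K$ above $q$ divides $3-\zeta$. This prime has norm $\le4^n$. It determines $d$, and since $q\nmid d$ it determines $\zeta$. Adding a prime above $3$, we obtain distinct primes $(\pi_1),\dots,(\pi_w)$.

If some $\pi_j$ does not divide $b$, then $\gamma=\pi_j/b$ is small. It satisfies (3), because $\pi_j$ ramifies in $K(\gamma^{1/\ell})$ but not in $H_{\mathfrak b}$.

Otherwise extend $\sigma_x$ to $K^{\rm ab}$. The homomorphism $z\mapsto\sigma_x(z^{1/w})/z^{1/w}$ takes at most $w$ values. So it agrees on two of the $w+1$ products $\pi_1\cdots\pi_j$ with $0\le j\le w$. Hence it is trivial on some $\gamma=(\pi_{i+1}\cdots\pi_j)^{-1}$ with $i<j$, and this $\gamma$ is small and unobstructed.

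**II. $N(b)\le4^n$.** Call $\ell\mid w$ *critical* if $K(U^{1/\ell})\subset H_{\mathfrak b}$. At a non-critical $\ell$, condition (3) holds for every $\gamma$.

Let $\ell$ be critical. We claim that every $\mathfrak l\mid\ell$ divides $b$. Take the local units at $\mathfrak l$ modulo $\ell$-th powers, and factor out the class that generates the unramified extension of degree $\ell$. The resulting $\mathbb F_\ell$-space $V_{\mathfrak l}$ has dimension $(K_{\mathfrak l}:\mathbb Q_\ell)$, and the Hilbert symbol is non-degenerate on it.

The space $U/U^\ell$ has dimension $n/2$. It injects into $\bigoplus_{\mathfrak l\mid\ell} V_{\mathfrak l}$ because $h=1$, and its image is totally isotropic by the product formula. If $\mathfrak l\nmid b$, then $\mathfrak l$ is unramified in $K(U^{1/\ell})$, so the image has component $0$ at $\mathfrak l$. It would then lie in a non-degenerate space of dimension $<n$, which is impossible. This proves the claim.

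Since $N((1-\zeta_\ell)^\ell)=\ell^{n\ell/(\ell-1)}\ge4^n\ge N(b)$, some $\mathfrak l=(\varpi_\ell)$ above $\ell$ satisfies $1\le v_{\mathfrak l}(b)\le s_{\mathfrak l}$. Put $\gamma=\prod\varpi_\ell^{-1}$, the product being over the critical $\ell$. If there are none, put $\gamma=1/b$.

Then $\gamma$ is small. For critical $\ell$, the conductor of $K(\gamma^{1/\ell})$ does not divide $b$, by (0.3). So (3) holds. ∎

**Remarks on § 2.** Under GRH, (2.2) is due to Cooke, Weinberger and Lemmermeyer [CW, Lem]. Statements (2.2) and (2.3) prove Theorem A except in the signatures $(2,0)$, $(3,0)$ and $(1,2)$, to which we now turn.

## § 3 Quadratic, Cubic and Quintic Fields

Let $K$ have signature $(2,0)$, $(3,0)$ or $(1,2)$. We can no longer reach every ray class with a single prime, and shall use products of up to four primes. For $n=2$ we need two more quoted results.

Put $L=\log X$ and $W=\exp(L^{0.24})$. An integer is *rough* if it has no prime factor $\le W$. Fix $0.1<\nu_1<\dots<\nu_J<0.2$, and let $\mathcal P_j$ be the set of primes in $[\exp L^{\nu_j},\exp 2L^{\nu_j}]$. Let $\omega_j(m)$ count the prime divisors of $m$ in $\mathcal P_j$, and put
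$$\mathcal P=\bigcup_j\mathcal P_j,\qquad\mathcal W(m)=\prod_{j=1}^J\frac{2^{1-\omega_j(m)}\,\omega_j(m)}{\sum_{p\in\mathcal P_j}1/p}.$$
The following is [O1, Lemma 10.2], in the form stated in [O2, § 4].

> **(3.1)** *Fix $\delta,C,D>0$, and let $J$ be sufficiently large. Let $|G|\le1$ and $G(pm)=G(m)$ for all $m$ and all $p\in\mathcal P$. Let $Y_1,Y_2\ge X^\delta$ with $Y_1Y_2\asymp X$. Let $\alpha$ and $\beta$ be bounded by $L^C$ and supported on rough integers in $[Y_1,2Y_1]$ and $[Y_2,2Y_2]$. Suppose that for every fixed $A$*
> $$\sum_{m\in I}\alpha_m\chi(m)m^{it}\ll_AY_1L^{-A},$$
> *uniformly for intervals $I$, characters $\chi$ of modulus $\le L^A$, and $|t|\le X^2$. Then*
> $$\sum_{m,m'}\alpha_m\beta_{m'}G(mm'-1)\mathcal W(mm'-1)\ll XL^{-D}.$$

The second is a case of a theorem of Harcos [Ha, Theorem 1].

> **(3.2)** *Let $\lambda(m)$ be the normalized coefficients of a fixed holomorphic or Maass cusp form of any level and character. Let $\Psi_1$ be a fixed smooth function supported in $(1,2)$. For coprime $e,e'\ge1$, $j\ne0$ and $1\le Y,Y'\le Y_0$,*
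> $$\sum_{em-e'm'=j}\lambda(m)\overline{\lambda(m')}\,\Psi_1(em/Y)\overline{\Psi_1(e'm'/Y')}\ll Y_0^{9/10+\varepsilon}.$$

We call $\tau\in\operatorname{Gal}(K^{\rm ab}/K)$ **good** if it moves $\zeta_\ell$ for every odd $\ell$ and moves the square root of some unit. A good $\tau$ is **minimal** if it moves $\sqrt{-1}$.

> **(3.3)** *Let $\tau$ be good and $H/K$ finite abelian. Then there are infinitely many primes $\mathfrak p$ of degree $1$ with Frobenius $\tau|_H$ such that $U$ maps onto $(R/\mathfrak p)^\times$.*

*Proof.* Take $\Gamma=U$. We may assume $\sqrt U\subset H$, so that $i(\mathfrak p)$ is odd.

For $n=3$ or $5$, adjoin all $\zeta_\ell$ with $\ell<100$ to $H$. The left side of (1) is then less than $0.01+\log(8/3)<1$, and (1.2) applies.

Let $n=2$. Enlarge $H$ so that it is Galois over $\mathbb Q$, with maximal abelian subfield $\mathbb Q(\zeta_M)$ and $4\mid M$. Let $\tau$ act there as $t\bmod M$. We double $M$ and choose the extension of $\tau|_H$ so that $t\not\equiv1$ modulo the $2$-part of $M$. Then $c=\gcd(t-1,M)$ is a power of $2$, and $(t-1)/c$ is prime to $M$.

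The letter $a$ will denote integers composed of primes in $\mathcal P$. Let $G$ be the indicator function of the numbers $caQ$ with $Q>X^{0.9}$ prime, and put
$$\Phi(m)=G(m-1)\mathcal W(m-1).$$
This function is bounded. Put $\eta=10^{-3}$. Taking one prime from each $\mathcal P_j$ for the lower bound, and using Rankin's trick with exponent $L^{-0.2}$ for the upper bounds, we find
$$1\le\sum_{a\le X^\eta}\frac{\mathcal W(a)}a\ll1,\qquad\sum_{a>X^\eta}\frac{\mathcal W(a)}a\ll\exp(-\eta L^{0.8}).\tag{4}$$

Let $\psi$ be a character of $\operatorname{Gal}(H/K)$ that does not factor through $\operatorname{Gal}(\mathbb Q(\zeta_M)/K)$. It differs from its conjugate over $\mathbb Q$. By Hecke and Maass, $Z=L(s,\psi)$ is therefore the $L$-function of a primitive cusp form. With $\Psi$ as in § 1, we shall prove
$$\sum_m\Lambda_Z(m)\Phi(m)\Psi(m/X)\ll XL^{-2},\tag{5}$$
$$\sum_{m\equiv t\ (M)}\Lambda(m)\Phi(m)\Psi(m/X)\gg XL^{-1}.\tag{6}$$

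These estimates suffice. By orthogonality, they show that the primes with Frobenius $\tau$ and $N\mathfrak p=caQ+1$ have mass $\gg X/L$. By (2), those for which a prime of $\mathcal P$ divides $i(\mathfrak p)$ have mass $o(X/L)$. By the argument of range (v), $Q$ divides $i(\mathfrak p)$ for only $O(X^{0.2})$ of them. All the others have $i(\mathfrak p)=1$.

To prove (5) and (6), we restrict to rough $m$ and apply (V) with $V=X^\eta$, taking $Z=\zeta(s)$ in (6). We call $O(XL^{-2})$ *negligible*. We call a function *divisor-bounded* if it is bounded by a fixed power of $L$ times a fixed power of the divisor function.

*The bilinear terms.* In (5) take $\alpha=\Lambda_Z^>$ and $\beta=\mu_Z^>*\lambda$. Since $\beta$ is divisor-bounded, the terms with $|\beta_{m'}|>L^C$ contribute $O(XL^{O(1)-C})$, and we discard them. In (6) detect the congruence by characters $\chi_0\bmod M$, and take $\alpha=\chi_0\mu^>$ and $\beta=\chi_0(\Lambda^>*1)$.

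Split into dyadic ranges, and separate the variables in $\Psi$ by Mellin inversion, truncated at height $L$. We must check the hypothesis on $\alpha$ in (3.1). The relevant Dirichlet series are $-L'/L(s,\psi\chi)$ and $1/L(s,\chi_0\chi)$, with the Euler factors at $p\le W$ removed. By (0.2) they are holomorphic in $\operatorname{Re}s>7/8$.

The Borel–Carathéodory and three-circles theorems bound these series by $O(\exp L^{1/2})$ for $\operatorname{Re}s\ge1-1/\log W$ and $|\operatorname{Im}s|\le X^3$; the removed Euler factors cost only $L^{O(1)}$. Moving the contour in Perron's formula to this line saves $Y_1^{-1/\log W}\le\exp(-\eta L^{0.76})$. So (3.1) applies, and the bilinear terms are negligible for a large fixed $J$.

*The linear terms in (5).* These have the form
$$1_{m\text{ rough}}\sum_{d\mid m}(c_d+c_d'\log m)\lambda(m/d),$$
where $d\le V^2$ is rough and the coefficients are divisor-bounded.

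The fundamental lemma of the sieve [IK, Lemma 6.3] gives weights $|\xi_e|\le1$, supported on $e\le X^\eta$ with prime factors $\le W$, such that
$$\sum_{m\le2X}\Big|1_{m\text{ rough}}-\sum_{e\mid m}\xi_e\Big|\ll X\exp(-L^{1/2}).$$
By Cauchy's inequality we may replace the roughness condition by this sieve sum. By (4) we may likewise discard $a>X^\eta$.

Since $d$ is rough, $e\mid m$ is equivalent to $e\mid m/d$. The Hecke relations express $1_{e\mid m'}\lambda(m')$ as a combination of the $\lambda(m'/ee_1)$ with $e_1\mid e$; we set $\lambda=0$ at non-integers. We are left with sums
$$S=\sum_{Y<a\le2Y}\mathcal W(a)\sum_Qg(caQ+1),\qquad g(m)=\Psi_1(m/X)\sum_{d\le X^{4\eta}}c_d''\,\lambda(m/d).$$
Here $\exp(L^{0.1})\ll Y\le X^\eta$, the $c_d''$ are divisor-bounded, and $\Psi_1$ is $\Psi$ or $\Psi\cdot\log$.

Apply Cauchy's inequality in $k=cQ$, and extend the sum to all integers $k$:
$$|S|^2\ll\frac XY\sum_{a,a'}\Big|\sum_kg(ak+1)\overline{g(a'k+1)}\Big|.$$
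Each $a$ has a common factor with only $O(YL\exp(-L^{0.1}))$ numbers $a'$, and $\sum_{a,k}|g(ak+1)|^2\ll XL^{O(1)}$. So the pairs that are not coprime contribute $X^2L^{O(1)}\exp(-L^{0.1})$.

For coprime $a,a'$, the pairs $(dm,d'm')=(ak+1,a'k+1)$ are exactly the solutions of
$$a'dm-ad'm'=a'-a.$$
The right side is not $0$. For fixed $a,a',d,d'$ we divide by $\gcd(a'd,ad')$ and apply (3.2) with $Y_0=2XY$. The coprime pairs thus contribute
$$\ll XY\cdot X^{8\eta+\varepsilon}(XY)^{9/10}\ll X^{1.92}.$$
This proves (5).

*The linear terms in (6).* Again we may take $a\le X^\eta$. The condition $caQ+1\equiv t\bmod M$ places $Q$ in a prime residue class mod $M/c$. We sieve $caQ+1$ by the primes $p\le W$ with $p\nmid Ma$, using the fundamental lemma and the Bombieri–Vinogradov theorem. For rough $d\le V^2$ we have $d/\varphi(d)=1+O(L/W)$, and we obtain
$$\sum_{\substack{m\equiv t\ (M),\ d\mid m\\ m\text{ rough}}}\Phi(m)\Psi_1(m/X)=\frac1d\int\Psi_1(y/X)\varrho(y)\,dy+E_d.$$
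Here $\sum_d|E_d|\ll XL^{-10}$ and
$$\varrho(y)=\sum_{a\le X^\eta}\frac{\mathcal W(a)}{\varphi(M/c)\,ca\log\frac{y-1}{ca}}\prod_{p\le W,\ p\nmid Ma}\Big(1-\frac1{p-1}\Big).$$

The same formula holds with $\Phi$ replaced by the monotone function
$$\Phi_0(y)=\varrho(y)\,M\prod_{p\le W,\ p\nmid M}(1-1/p)^{-1}.$$
By (4), $\Phi_0\asymp1/L$ on $[X,2X]$. The bilinear term for $\Phi_0$ is negligible, by partial summation and the cancellation in $\alpha$ proved above. So we may replace $\Phi$ by $\Phi_0$ in (6), and the prime number theorem modulo $M$ completes the proof. ∎

> **(3.4)** *If $K$ has signature $(2,0)$, $(3,0)$ or $(1,2)$ and $h=1$, then $K$ is 2-stage norm-Euclidean.*

*Proof.* The fields of discriminant $5$, $49$ and $169$ are norm-Euclidean [Lem, §§ 3, 4], so we exclude them.

*Adjusting automorphisms.* Let $\ell\ge5$, and let $I_\ell\subset\operatorname{Gal}(K^{\rm ab}/K)$ be generated by the inertia groups above $\ell$. Put $e=n$ if $\ell$ is totally ramified, and $e=1$ otherwise. Since $n$ is prime, $I_\ell$ acts on $\zeta_\ell$ through the group of $e$-th powers mod $\ell$.

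The squares in $I_\ell$ fix all square roots of elements of $K$, and all $\zeta_{\ell'}$ with $\ell'\ne\ell$. They act on $\zeta_\ell$ in $(\ell-1)/\gcd(2e,\ell-1)$ ways. This number is $2$ for $\ell=5$ and at least $3$ for $\ell\ge7$, unless $e=n$ and $(n,\ell)$ is $(2,5)$, $(3,7)$, $(3,13)$ or $(5,11)$.

In these four cases, Abhyankar's lemma and $h=1$ force $K$ to be the real subfield of degree $n$ of $\mathbb Q(\zeta_\ell)$. Such fields are excluded or have the wrong signature. In particular, $5$ and $15$ are not squares in $K$. To *adjust* an automorphism means to multiply it by one square from each $I_\ell$ with $\ell\geq5$. This infinite product converges.

*Choice of $\gamma$.* Let $\mathfrak b=(b)$. For odd $n$ take $\gamma=1/b$.

For $n=2$ we choose a small $\gamma$ with odd valuation at a prime $\pi\nmid15$. If such a prime divides $b$, take $\gamma=1/\pi$. Otherwise, if $N(b)>4$, take $\gamma=\pi/b$ with $\pi\mid2$. The only remaining case is $N(b)=3$, and then $x\in F_1$.

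*Factoring $\sigma_x$.* Extend $\sigma_x$ to an automorphism $\sigma$ of $K^{\rm ab}$. If $\sigma$ fixes $\sqrt3$, put $\tau_0=1$. Otherwise choose $\tau_0$ that fixes $\sqrt{-1}$ and moves both $\sqrt3$ and the square root of a fundamental unit. After adjustment, this $\tau_0$ is good.

Next multiply $\gamma$ by a unit so that
$$\tau_0\text{ fixes }\sqrt{\pm\gamma},\qquad\gamma\notin\langle-1,3,5\rangle K^{\times2}.\tag{7}$$
For $n=2$ the second condition is automatic. For odd $n$, at least two classes of $U/\pm U^2$ satisfy the first condition. At most one class violates the second, as we see by taking norms.

Choose the sign of $\gamma$ so that it is negative at some real place. Complex conjugation at that place moves $\sqrt\gamma$ and is trivial on $H_{\mathfrak b}(\sqrt3)$. Multiplying $\sigma$ by it if necessary, we arrange that $\sigma'=\sigma\tau_0^{-1}$ lies in the stabilizer $\mathcal H$ of $\sqrt3$ and $\sqrt\gamma$.

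By (7), neither $-1$ nor $5$ lies in $\langle3,\gamma\rangle K^{\times2}$. So some $\rho\in\mathcal H$ moves both $\sqrt{-1}$ and $\sqrt5$.

Let $\theta\in\mathcal H$ fix $\sqrt{-1}$. We adjust $\rho$ so that its action on each $\zeta_\ell$ with $\ell\ge5$ differs from that of $1$ and that of $\theta$. For $\ell\ge7$ there are at least three choices. For $\ell=5$ there are two, and both move $\zeta_5$. Then $\rho$ and $\theta\rho^{-1}$ are minimal.

In particular $\mathcal H$ contains a minimal element $\rho_0$. Taking $\theta=\sigma'$ or $\theta=\sigma'\rho_0^{-1}$, we obtain
$$\sigma=\tau_0\tau_1\cdots\tau_k,\qquad k\le3,$$
with $\tau_1,\dots,\tau_k\in\mathcal H$ minimal. We omit $\tau_0$ if it is $1$.

*Choice of primes.* Use (3.3) to choose $\mathfrak p_0,\dots,\mathfrak p_k$ in turn. We require $\mathfrak p_j$ to have Frobenius $\tau_j$ on $H_{\mathfrak b}(\sqrt\gamma,\sqrt{-1})$, and on all $\zeta_\ell$ with $\ell\mid N\mathfrak p_i-1$ for some $i<j$. The numbers $(N\mathfrak p_j-1)/2$ are then pairwise coprime.

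The group $U^2$ maps onto the squares modulo each $\mathfrak p_j$, hence onto the squares in $(R/\mathfrak r)^\times$, where $\mathfrak r=\prod\mathfrak p_j$. Since $\gamma$ is such a square and $\mathfrak r$ has Artin symbol $\sigma_x$, (0.1) gives $x\in F_2$. ∎

This completes the proof of Theorem A.

**Remarks on § 3.** The weight $\Phi$, and lower bounds of the type (6), come from [O1, O2]. They allow congruence conditions on a rational prime. Division chains require conditions in ray class fields that are not abelian over $\mathbb Q$, and (5) supplies these.

## § 4 The Euclidean Depth

We now allow any signature and any class number, and do not assume GRH.

> **(4.1)** *If $x$ has a small element, then $x\in F_3$. Hence $F_3=F_\infty$, and $F_3=K$ if $h=1$.*

*Proof.* Call $\ell\mid w$ *heavy* if $(1-\zeta_\ell)^\ell$ divides $\mathfrak b$, and *light* otherwise.

**1.** We choose a small $\gamma$ such that, for all heavy $\ell$ and all $j$,
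$$\text{if }\gamma\mathfrak b\text{ is the }\ell^j\text{-th power of an ideal, then so is }\mathfrak b.\tag{8}$$
If no $\ell$ is heavy, any small $\gamma$ will do.

Otherwise, for each heavy $\ell$ pick a prime $\mathfrak q_\ell\mid\mathfrak b$ whose exponent in $\mathfrak b$ has minimal $\ell$-adic valuation. Some heavy $\ell'$ lies below $\mathfrak q_\ell$ for at most one index $\ell$. Both $(1-\zeta_{\ell'})^{-1}$ and $(1-\zeta_{\ell'})^{-2}$ are small, and they leave the exponents of the other $\mathfrak q_\ell$ unchanged.

For the exceptional index, they change the exponent $v$ into $v-e$ and $v-2e$, for some $e$. Since $v=2(v-e)-(v-2e)$, one of these has $\ell$-adic valuation at most that of $v$. This choice satisfies (8).

**2.** Let $T$ be the set of primes dividing $w$, $\mathfrak b$ or $\gamma\mathfrak b$. Choose $y_0\in x+R$ with $y_0\mathfrak b$ prime to $T$.

Each light $\ell$ has a prime $\mathfrak l$ with $v_{\mathfrak l}(\mathfrak b)\le s_{\mathfrak l}-1$. At $\mathfrak l$ we are therefore free to multiply $y_0$ by any local unit $\equiv1\bmod\mathfrak l^{s_{\mathfrak l}-1}$. By (0.3) and the Chinese remainder theorem, we can arrange that $z=\gamma/y_0$ has $K(z^{1/\ell})$ ramified at a prime above $\ell$, for every light $\ell$.

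Let $(\ ,\ )_v$ be the Hilbert symbol of order $w$. We claim that there is a totally positive $s\in\mathfrak b^{-1}$, with $\mathfrak s=s\mathfrak b$ prime to $T$, such that
$$\prod_{v\in T}(s,z)_v=1.\tag{9}$$
The symbols $(u,z)_v$, for $v\in T$ and local units $u$, generate the group $\mu_w^j$ of $j$-th powers of the $w$-th roots of unity, for some $j\mid w$. Then $K(z^{1/j})$ is unramified at $T$. So $j$ has only heavy prime factors, and it divides $v(z)=v(\gamma\mathfrak b)$ for all $v\in T$.

By (8), $j$ divides every $v(\mathfrak b)$. Hence the product in (9) lies in $\mu_w^j$ whenever $v(s)=-v(\mathfrak b)$ on $T$. Changing the unit parts of $s$ at $T$ makes it $1$, and the approximation theorem gives the claim.

**3.** Choose principal primes $(\pi_1)$ and $(\pi_2)$, unramified of degree $1$, prime to $T$ and $\mathfrak s$, and lying above rational primes $p_1\ne p_2$. Let $\epsilon\equiv1\bmod\mathfrak s\pi_1\pi_2$ be a unit of infinite order.

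Because $p_1\ne p_2$, the powers of $\epsilon$ are dense in an open subgroup of $\mathbb Z_{p_1}^\times\times\mathbb Z_{p_2}^\times$. So for some $k$, every element $\equiv1\bmod(\pi_1\pi_2)^k$ is congruent to a power of $\epsilon$ modulo any given power of $\pi_1\pi_2$.

**4.** Consider the $y\in x+R$ satisfying these two conditions:

- $y/y_0$ is the $w$-th power of a local unit at each $v\in T$;
- $y\equiv\gamma\bmod\mathfrak s(\pi_1\pi_2)^k$.

Such $y$ exist. As in (0.1), the ideals $y\mathfrak b$ include all integral ideals of some ray class.

The group $\Gamma=\langle U,\pi_1,\pi_2\rangle$ has rank $\ge3$. So (1.2) gives such a $y$ for which $\mathfrak p=y\mathfrak b$ is prime and $i(\mathfrak p)\mid w$.

Apply the product formula to $(s,\gamma/y)_v$. The primes in $T$ contribute $1$ by (9). So do the infinite places, and the primes dividing $\mathfrak s$, where $\gamma/y\equiv1$. At all other primes except $\mathfrak p$, both arguments are units. Hence $s$ is a $w$-th power mod $\mathfrak p$.

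It follows that $sg\equiv1\bmod\mathfrak p$ for some $g=u\pi_1^{e_1}\pi_2^{e_2}$ with $u\in U$ and $e_1,e_2\ge0$. By step 3, there is a power $u'$ of $\epsilon$ with $u'\gamma\equiv y\bmod g\mathfrak s$. Put
$$x_1=y,\qquad x_2=sg,\qquad x_3=u'\gamma.$$
Then $1-x_2\in\mathfrak p\mathfrak b^{-1}=x_1R$ and $x_1-x_3\in g\mathfrak s\mathfrak b^{-1}=x_2R$. So this is a chain, and $N(x_3)<1$. ∎

The bound $3$ is attained among the imaginary bicyclic fields.

> **(4.2)** *Let $m\ge46$ be square-free and prime to $7$, with $m\equiv6\bmod20$. Then $K=\mathbb Q(\sqrt{35},\sqrt{-m})$ has Euclidean depth $3$.*

*Proof.* Let $k=\mathbb Q(\sqrt{35})$, with fundamental unit $\epsilon=6+\sqrt{35}$. Its prime $\mathfrak p_5$ above $5$ splits in $K$ as $\mathfrak c\bar{\mathfrak c}$.

We claim that every $z\in\mathfrak c^{-1}$ with $0<N(z)<16$ has the form $\pm\epsilon^j$. The different $\mathfrak D$ of $K/k$ has norm $4m^2$, and $z-\bar z\in\mathfrak p_5^{-1}\mathfrak D$. So $z\notin k$ would give
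$$N(z)\ge N(z-\bar z)/16\ge m^2/100>16.$$
Thus $z\in\mathfrak c^{-1}\cap k=\mathcal O_k$, and its norm from $k$ has absolute value $<4$. The values $\pm2$ and $\pm3$ are not squares mod $5$, which proves the claim. In particular $U=\pm\epsilon^{\mathbb Z}$.

In a multiquadratic field, ramification indices are at most $4$ at $2$, and at most $2$ elsewhere. These values are already attained in $K$ at $2$ and $5$. So $K(\sqrt{-1},\sqrt2,\sqrt5)/K$ is unramified. Since $2\epsilon=(\sqrt5+\sqrt7)^2$, this extension contains $\sqrt{2u}$ for every unit $u$.

Take $x$ with $\mathfrak b=2\mathfrak c$. Its small elements are the numbers $u/2$ with $u\in U$, so $x\in F_3$ by (4.1). No $x_1$ is small, because $R+x_1R=\mathfrak b^{-1}\neq\frac12R$. This also excludes $x_2=0$.

Suppose that $x_2=u/2$. Then $u/2\equiv1$ modulo the odd ideal $\mathfrak r=x_1\mathfrak b$, so $\mathfrak r$ has trivial Artin symbol in $K(\sqrt{2u})$. This extension is unramified, and $\mathfrak r$ lies in the ideal class of $\mathfrak c$. Hence $2u$ is a square mod $\mathfrak c$. But $2u\equiv\pm2$ in $R/\mathfrak c=\mathbb F_5$. So $x\notin F_2$. ∎

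Together, (4.1) and (4.2) prove Theorem B.

**Remarks on § 4.** Raising the rank by auxiliary primes goes back to the admissible primes of Clark and Murty [CM]; compare Vsemirnov [Vs] for $\mathbb Z[1/p]$. Statement (4.2) shows that the class number hypothesis in (2.3) cannot be replaced by the mere existence of a small element.

## § 5 Exceptional Points

The next result holds in every signature and uses neither GRH nor (0.2). Put $K_{\mathbb R}=K\otimes\mathbb R$.

> **(5.1)** *Let $\kappa>0$. Only finitely many $x\in K_{\mathbb R}/R$ satisfy $N(1-q_2(x-q_1))\ge\kappa$ for all $q_1,q_2\in R$, and they all lie in $K/R$. In particular $K\setminus F_2$ is finite modulo $R$.*

*Proof.* Let $(\pi)$ be an unramified principal prime of degree $1$. As in step 3 of (4.1), choose $k$ so that every element $\equiv1\bmod\pi^k$ is congruent to a unit modulo any given power of $\pi$.

Let $\Sigma$ be the semigroup generated by $U$ and $\pi$, acting on the torus $K_{\mathbb R}/R$. It has three properties:

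- every positive power of $\pi$ generates $K$;
- under each embedding, some element of $\Sigma$ has absolute value $>1$;
- it contains two multiplicatively independent elements.

By Berend's theorem [Be], these imply that every proper closed $\Sigma$-invariant subset of the torus is finite.

Let $\Omega$ be the image in the torus of the open set $N(\pi^kz-1)<\kappa$. The points whose orbit misses $\Omega$ form a proper closed invariant set $Z$. So $Z$ is finite, and hence consists of torsion points.

If $x/\pi^k\notin Z$, there are $q\in\Sigma$ and $p\equiv1\bmod\pi^k$ with $N(qx-p)<\kappa$. Choose a unit $u\equiv p\bmod q$, and put $q_1=(p-u)/q$ and $q_2=q/u$. Then $1-q_2(x-q_1)=(p-qx)/u$ has norm $<\kappa$. ∎

**Remarks on § 5.** Cerri [Ce1] applied Berend's theorem to the ordinary Euclidean minimum in unit rank $>1$. The auxiliary prime lets us include rank $1$. By (5.1) and compactness, a 2-stage norm-Euclidean field is covered modulo $R$ by finitely many regions $N(x_1)<1$ or $N(x_2)<1$. So the finite coverings sought in [Lem, § 2] and [GMa] exist for all fields of class number $1$ in Theorem A.

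## § 6 Open Questions

1. Can GRH be removed from Theorem A in the signatures $(1,1)$, $(0,2)$, $(2,1)$ and $(0,3)$? By § 2, it would suffice to prove (1.2) without condition (1).
2. Which totally complex fields have Euclidean depth $3$?
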